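\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\poly}{poly}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\mm}{\mathbf m}
\newcommand{\rr}{\mathbf r}
\newcommand{\YY}{\mathbf Y}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Quasipolynomial bounds for progressions of every length in $\F_p^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Subsets of $\F_p^n$ without three-term progressions are exponentially
small, but slice rank lower bounds prevent the known proof from extending
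directly to longer progressions. We show by a density increment argument
that for every prime $p$ and every $3\le k\le p$, a subset of $\F_p^n$
with no nonconstant $k$-term arithmetic progression has density
$O(\exp(-n^c))$, where $c=c(p,k)>0$. A bound of the same form holds for
sets containing no affine subspace of a given dimension. The proof uses
Mili\'cevi\'c's quasipolynomial inverse theorem for the Gowers norms.
\end{abstract}

\section{Introduction}

Ellenberg and Gijswijt~\cite{EG17}, building on work of Croot, Lev, and
Pach~\cite{CLP17}, proved that a subset of $\F_p^n$ without three-term
progressions has exponentially small density when $p$ is a fixed odd
prime. In the formulation of Tao~\cite{Tao16}, the proof bounds the slice
rank of the tensor that detects progressions.

For longer progressions this approach is obstructed. Tao and
Sawin~\cite{TS16} found an obstruction at length eight, and Karingula and
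Lovett~\cite{KL26} showed that from length four onwards, a tensor
supported on exactly the progressions has full slice rank. They proved
the same for sunflowers. Buci\'c, He, and Lee~\cite{BHL26} have since
obtained exponential bounds for sunflowers by working with a different
relation. Much less is known for progressions of length $k\ge4$.
Furstenberg and Katznelson~\cite{FK85} showed that the density tends to
zero, and Green and Tao~\cite{GT12} bounded it by $O(n^{-c})$ for $k=4$.
We know of no published bound that saves more than a power of $n$ for any
$k\ge4$.

We ask how much of the exponential saving can be recovered without slice
rank. We obtain the bound $O(\exp(-n^c))$ for every length, and in fact
for every translation-invariant system of linear equations over $\F_p$.

The closest earlier results are those of Kelley and Meka~\cite{KM23}, who
proved bounds of this shape for three terms by analytic methods, and a
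recent preprint of OpenAI~\cite{OAI26}, which gives quasipolynomial bounds
for progressions of every length in the integers. The integer bound does
not transfer to $\F_p^n$, because the usual encoding of vectors by
integers loses an exponential factor in density. As we recall it, the
proof in~\cite{OAI26} combines a comparison under random shifts, a density
increment on the whole group, and a lifting step in which constraints are
counted degree by degree. Our argument has the same outline, and we claim
no credit for that plan. No result of~\cite{OAI26} is used below.

\subsection{Varieties and their types}

Fix a prime $p$ and an integer $3\le k\le p$, and put $s=k-2$. The letters
$G,G'$ denote finite-dimensional vector spaces over $\F_p$. A set is
\emph{progression-free} if it contains no nonconstant $k$-term
progression. We write $\E_Vf$ for the mean of $f$ on a set $V$, and call
$\E_V\one_A$ the \emph{density of $A$ on $V$}.

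The parameters $K,L,M$ are always at least $2$, and $\poly(L)$ denotes a
positive quantity that is at most $L^C$. Constants, including implied
ones, may depend on $p$, on $k$, and on parameters declared to be fixed.
They never depend on a dimension.

A \emph{type} is a tuple $\mm=(m_1,\ldots,m_s)$ of nonnegative integers,
and $|\mm|=m_1+\cdots+m_s$. A \emph{variety of type $\mm$} is a nonempty
subset of $G$ defined by the vanishing of $m_j$ polynomials of degree at
most $j$ for each $j$. The polynomials need not be homogeneous,
independent, or nonzero. By Warning's second theorem~\cite{War35}, such a
variety $V$ satisfies
\begin{equation}\label{eq:warning}
 |V|\ge p^{-s|\mm|}|G|.
\end{equation}

\subsection{Arithmetic progressions}

\paragraph{Three terms.}
Kelley and Meka showed that a set of density $e^{-L}$ either has about
the expected number of three-term progressions, or is denser by a constant
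factor on an affine subspace of codimension $\poly(L)$. The second
alternative can occur only $O(L)$ times in succession. Thus a set of this
density without three-term progressions exists only in dimension
$\poly(L)$.

\paragraph{Our results.}
The same conclusion holds for every length.

\begin{theorem}[Progressions of every length]\label{thm:main}
Let $p$ be prime and $3\le k\le p$. There are $c,C>0$, depending only on
$p$ and $k$, such that every $A\subseteq\F_p^n$ with no nonconstant
$k$-term arithmetic progression satisfies
\[
 |A|\le C\exp(-n^c)\,p^n.
\]
\end{theorem}

For $k=p$ the progressions are the affine lines. Iterating this case gives
subspaces of any dimension, together with a lower bound on their number.

\begin{corollary}[Affine subspaces]\label{cor:subspaces}
For every prime $p$ and every $t\ge1$ there is $C=C(p,t)$ with the
following property. If $L\ge2$ and $A\subseteq\F_p^n$ has density at least
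$e^{-L}$, then a uniformly random affine map $\F_p^t\to\F_p^n$ has its
image in $A$ with probability at least $\exp(-L^C)$. In particular, if
$n\ge2L^C+t$, then $A$ contains an affine subspace of dimension $t$.
\end{corollary}

The solutions of a translation-invariant homogeneous linear system over
$\F_p$ are the tuples $(\phi(v_1),\ldots,\phi(v_\ell))$, where the points
$v_i\in\F_p^t$ depend only on the system and $\phi$ ranges over affine
maps. Hence $A$ contains at least a proportion $\exp(-L^C)$ of the
solutions of any such system.

The first half of the proof of Theorem~\ref{thm:main} is a counting
result, in which varieties take the place of subspaces.

\begin{theorem}[Counting progressions]\label{thm:count}
There are $c,C>0$ with the following property. Let $A\subseteq G$ have
density $\alpha\ge e^{-L}$. Suppose that $A$ has density at most
$(1+c)\alpha$ on every variety defined by at most $L^C$ equations of
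degree at most $k-2$. Then
\[
 \E_{x,h\in G}\prod_{i=0}^{k-1}\one_A(x+ih)\ge\tfrac12\alpha^k.
\]
\end{theorem}

The second half is the iteration. Restricting to a subspace of the variety
after each increment would cost too much dimension. We instead find
increments on random subspaces of the variety and combine them into one
increment in the original space, with the same number of equations in each
degree. Both halves rest on a lemma proved in Section~\ref{sec:local}.
Section~\ref{sec:count} proves Theorem~\ref{thm:count}, and
Section~\ref{sec:iterate} proves Theorem~\ref{thm:main} and
Corollary~\ref{cor:subspaces}.

\subsection{Gowers norms and three quoted results}

Put $\chi(a)=e^{2\pi ia/p}$ for $a\in\F_p$. A complex function is
\emph{bounded} if its modulus is at most $1$. The \emph{bias} of
$P:G\to\F_p$ is $|\E_G\chi(P)|$, and $\partial_hP(x)=P(x+h)-P(x)$. With
$\mathcal C$ denoting complex conjugation, the Gowers norms~\cite{Gow01}
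are defined by
\[
 \|f\|_{U^t}^{2^t}=\E_{x,h_1,\ldots,h_t}\prod_{v\in\{0,1\}^t}
 \mathcal C^{|v|}f(x+v_1h_1+\cdots+v_th_t).
\]
We use the Gowers--Cauchy--Schwarz inequality and the bound
$|\E f\chi(P)|\le\|f\|_{U^t}$ for $\deg P<t$. We also use the following
standard estimate. If $H_1,\ldots,H_j$ are subspaces of $G$, each $g_i$ is
bounded and invariant under translation by $H_i$, and $S:G\to\F_p$, then
\begin{equation}\label{eq:box}
 \bigl|\E_G\,\chi(S)g_1\cdots g_j\bigr|^{2^j}
 \le\E_{x\in G}\,\E_{h_1\in H_1,\ldots,h_j\in H_j}
 \chi\bigl(\partial_{h_1}\cdots\partial_{h_j}S(x)\bigr).
\end{equation}
To see this, evaluate the functions at $x+h_1+\cdots+h_j$ and apply
Cauchy--Schwarz once for each $h_i$.

The proof takes three substantial results as input. The first is from a
recent preprint of Mili\'cevi\'c~\cite{Mil26}. Green and
Peluse~\cite{GP26} have since obtained polynomial bounds for $t=4$.

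\begin{theorem}[Mili\'cevi\'c]\label{thm:inverse}
Let $2\le t<p$. If $f$ is bounded on $G$ and $\|f\|_{U^t}\ge e^{-L}$, then
there is a polynomial $Q:G\to\F_p$ of degree at most $t-1$ with
$|\E_Gf\chi(-Q)|\ge\exp(-\poly(L))$.
\end{theorem}

The second is the polynomial bound for partition rank in terms of analytic
rank~\cite{Jan20,Mil19}.

\begin{theorem}[Janzer; Mili\'cevi\'c]\label{thm:rank}
Let $1\le j<p$. If $\deg P\le j$ and $\|\chi(P)\|_{U^j}\ge e^{-L}$, then
\[
 P=Q_0+\sum_{i=1}^rQ_iQ_i',\qquad r\le\poly(L),
\]
where $\deg Q_0<j$, the $Q_i,Q_i'$ with $i\ge1$ are nonconstant, and
$\deg Q_i+\deg Q_i'\le j$. In particular, this holds if $P$ has bias atleast $e^{-L}$.
\end{theorem}

For $j=1$ this says that $P$ is constant. For $j\ge2$ one applies the
cited bound to the multilinear form
$\partial_{h_1}\cdots\partial_{h_j}P$, whose bias is
$\|\chi(P)\|_{U^j}^{2^j}$, sets all the $h_i$ equal, and divides by $j!$.

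The third is the finite field mixing theorem of Kelley and
Meka~\cite{KM23}; see also~\cite{BS23}. A subset of an affine space is
\emph{$(r,\eps)$-flat} there if its density on every affine subspace of
codimension at most $r$ is at most $1+\eps$ times its density on the whole
space. Put $\mu_B=\one_B/\E_G\one_B$. Convolutions and $L^q$ norms are
taken with respect to the uniform probability measure.

\begin{theorem}[Kelley--Meka]\label{thm:km}
For every $\eps>0$ there are $\eps_0\in(0,1]$ and $C$ such that any two
$(K^C,\eps_0)$-flat sets $B,B'\subseteq G$ of density at least $e^{-K}$
satisfy $\|\mu_B*\mu_{B'}-1\|_K\le\eps$.
\end{theorem}

\paragraph{Exponential bounds.}
Theorem~\ref{thm:main} falls short of an exponential saving, and we make
no attempt to optimize its exponent $c$. The question behind~\cite{KL26}
is therefore still unanswered: for $k\ge4$, does every progression-free
subset of $\F_p^n$ have size $O((p-\eps)^n)$ for some $\eps>0$?

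\paragraph{AI methodology.}
The arguments and the text of this paper were produced by an AI system,
Claude. They have not been refereed or formally verified.

\section{Local and global polynomials}\label{sec:local}

We will meet the following situation twice. A function on a set $X$ is
pulled back along a random map $\phi:G'\to X$, and for many $\phi$ the
pullback has positive mean on some variety in $G'$. The equations of that
variety are \emph{local}: they can depend on $\phi$ in any way. We want a
single subset of $X$ that works for many $\phi$. This section reduces the
problem to the corresponding problem for one polynomial phase.

\subsection{Decoding one polynomial}

Let $0\le d\le s$. Our data consist of a finite set $X$, a random map
$\phi:G'\to X$, a family $\cF$ of bounded functions on $X$, and families
$\cZ_1,\ldots,\cZ_d$ of functions $X\to\F_p$. The members of $\cZ_j$ are
the \emph{global functions of weight $j$}. We require $F\chi(Z)\in\cF$ for
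every $F\in\cF$ and every global $Z$.

The data are \emph{$(K,K')$-decodable} if the following holds for all
$1\le j\le d$ and $F\in\cF$. Let $E$ be an event of probability at least
$e^{-K}$, and suppose that each $\phi\in E$ is assigned a polynomial
$Y_\phi$ on $G'$, of degree at most $j$, with
\begin{equation}\label{eq:local-correlation}
 \bigl|\E_{u\in G'}F(\phi(u))\chi(Y_\phi(u))\bigr|\ge e^{-K}.
\end{equation}
Then there are $Z\in\cZ_j$ and an event $E'\subseteq E$ of probability at
least $e^{-K'}$ on which $Y_\phi-Z\circ\phi$ is a polynomial of degree at
most $j$ with bias at least $e^{-K'}$.

\subsection{Removing the local polynomials}

For polynomials in variables with positive integer weights, the weighted
degree of a monomial is the sum of the weights of its factors. A
\emph{system of type $\rr$} is a list consisting, for each $j$, of $r_j$
polynomials of weighted degree at most $j$. Substituting a polynomial of
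weighted degree at most $j$ for a variable of weight $j$ preserves the
type. The next proof introduces many variables, but it changes the
equations only by such substitutions.

\begin{lemma}[Removing local polynomials]\label{lem:remove}
Fix $C_0\ge1$. There is $C$ with the following property. Suppose the data
are $(K,K^{C_0})$-decodable for all $L\le K\le L^C$. Let $F\in\cF$ be
real-valued, and let $\rr$ be a type with $|\rr|\le L$ and $r_j=0$ for
$j>d$. Suppose that, with probability at least $e^{-L}$, some variety
$W_\phi\subseteq G'$ of type $\rr$ satisfies
\[
 \E_uF(\phi(u))\one_{W_\phi}(u)\ge e^{-L}.
\]
Then there are a list $\ZZ$ of at most $L^C$ global functions and a system
$\Gamma$ of type $\rr$, in variables of the corresponding weights, such
that $W=\{x\in X:\Gamma(\ZZ(x))=0\}$ satisfies
\[
 \Pr_\phi\Bigl[\E_u(F\one_W)(\phi(u))\ge\exp(-L^C)\Bigr]\ge\exp(-L^C).
\]
\end{lemma}

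\begin{proof}
We prove the following assertion for $j=d,d-1,\ldots,0$. There are
$M=\poly(L)$ and a list $\ZZ$ of at most $M$ global functions such that,
with probability at least $e^{-M}$,
\begin{equation}\label{eq:state}
 \E_uF(\phi(u))\,
 \one\bigl[\Gamma_\phi\bigl(\ZZ(\phi(u)),\YY_\phi(u)\bigr)=0\bigr]
 \ge e^{-M}
\end{equation}
for some system $\Gamma_\phi$ of type $\rr$ and some list $\YY_\phi$ of at
most $M$ polynomials on $G'$. Each member of $\YY_\phi$ is given a weight
in $\{1,\ldots,j\}$ that is at least its degree.

For $j=d$, take $\ZZ$ empty, let $\YY_\phi$ be the polynomials defining
$W_\phi$, and let $\Gamma_\phi$ be the list of variables. Now suppose the
assertion holds for some $j\ge1$. We remove the local variables of weight
$j$.

\medskip
\noindent\emph{Polynomials without correlation.}
Fix $\phi$ satisfying~\eqref{eq:state}. Write $\YY_\phi=(\YY,\YY')$, where
$\YY$ is the part of weight $j$, and denote the variables of $\Gamma_\phi$
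by $(z,y,y')$. The indicator of $\Gamma_\phi=0$ has a Fourier expansion in
the characters $\chi(\xi\cdot z+\lambda\cdot y+\lambda'\cdot y')$. There
are at most $p^{2M}$ terms, with coefficients of modulus at most $1$. Put
$\eta=\frac12e^{-M}p^{-2M}$, and call $\lambda$ \emph{relevant} if
\begin{equation}\label{eq:relevant}
 \Bigl|\E_u\bigl(F\chi(\xi\cdot\ZZ)\bigr)(\phi(u))\,
 \chi\bigl(\lambda\cdot\YY(u)+\lambda'\cdot\YY'(u)\bigr)\Bigr|\ge\eta
\end{equation}
for some $\xi,\lambda'$.

Choose relevant vectors $\lambda_1,\ldots,\lambda_b$ that form a basis for
the span of all relevant vectors, with witnesses $\xi_l,\lambda_l'$.
Extend them to a basis of the whole space of $\lambda$'s, and put
$\lambda'_l=0$ for $l>b$. Use
$\tilde y_l=\lambda_l\cdot y+\lambda'_l\cdot y'$ as the new local
variables of weight $j$. This invertible change of variables preserves the
type.

Averaging the indicator over the variables $\tilde y_l$ with $l>b$ deletes
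exactly those Fourier terms whose $\lambda$ lies outside the span of the
relevant vectors. The left side of~\eqref{eq:state} therefore changes by
at most $p^{2M}\eta=\frac12e^{-M}$. Since $F$ is real, we can substitute
constants for these variables so that the left side is still at least
$\frac12e^{-M}$. The remaining local polynomials of weight $j$ are
\[
 Y_{\phi,l}=\lambda_l\cdot\YY+\lambda'_l\cdot\YY'\qquad(1\le l\le b).
\]

\medskip
\noindent\emph{Polynomials with correlation.}
There are at most $(M+1)p^{M^2}$ possibilities for
$(b,\xi_1,\ldots,\xi_b)$. Pass to an event $E$ of probability at least
$\exp(-\poly(M))$ on which this tuple is constant. Choose $K=\poly(L)$
with $K\ge L$ and
\[
 e^{-K}\le\min\{\eta,\ \Pr(E)/(2M)\}.
\]

Fix $l\le b$. Say that $Z\in\cZ_j$ \emph{explains} $\phi\in E$ if
$Y_{\phi,l}-Z\circ\phi$ has degree at most $j$ and bias at least
$\exp(-K^{C_0})$. By~\eqref{eq:relevant}, decodability applies to the
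function $F\chi(\xi_l\cdot\ZZ)\in\cF$ and any subevent of $E$ of
probability at least $e^{-K}$. Apply it repeatedly to the part of $E$ not
yet explained. This gives a list of at most $\exp(K^{C_0})$ functions that
together explain all of $E$ except an event of probability less than
$e^{-K}$.

Make such a list for each $l$, always with the same $K$. At least half of
$E$ is explained for all $l$ simultaneously. Hence one choice
$Z_1',\ldots,Z_b'$ from the lists works on an event of probability at
least $\frac12\Pr(E)\exp(-MK^{C_0})$. On that event,
Theorem~\ref{thm:rank} gives
\[
 Y_{\phi,l}=Z_l'\circ\phi+Q_{l,0}+\sum_iQ_{l,i}Q'_{l,i},
\]
with $\poly(K)$ local polynomials on the right, all of degree less than
$j$. Append the $Z'_l$ to $\ZZ$. Make each nonconstant local polynomial on
the right a new variable, with weight equal to its degree, and substitute
this expression for $\tilde y_l$. The expression has weighted degree at
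most $j$, so the type is unchanged. This proves the assertion for $j-1$.

\medskip
\noindent\emph{Choosing one system.}
After $d$ steps no local polynomials remain, and we still have
$M=\poly(L)$. There are at most $p^{L(M+1)^d}$ systems of type $\rr$ in
the variables corresponding to $\ZZ$. Take $\Gamma$ to be the most likely
value of $\Gamma_\phi$.
\end{proof}

\section{Counting progressions}\label{sec:count}

Call a function $f:G\to[0,\infty)$ \emph{$(d,r)$-spread} if $\E_Wf\le1$
for every variety $W$ defined by at most $r$ equations of degree at most
$d$. For $d=0$ this means only that $\E_Gf\le1$.

We first show that products of random translates of spread functions are
nearly spread in one degree lower. Repeating this bounds averages over
grids from above. A Cauchy--Schwarz argument then turns these upper bounds
into the lower bound of Theorem~\ref{thm:count}.

\subsection{From a convolution to a subspace}

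The following consequence of Theorem~\ref{thm:km} will be applied once all
local polynomials have been removed. Its proof cuts a product set into
products of flat sets, an idea used by Jaber, Liu, Lovett, Ostuni, and
Sawhney~\cite{JLLOS25}.

\begin{lemma}\label{lem:convolution}
Fix $0<\eps\le1$. Let $a,b:G\to[0,1]$ and put $\Phi=a-(1+\eps)b$. If
$B,B'\subseteq G$ satisfy
\[
 \E_{x,y}\one_B(x)\one_{B'}(y)\Phi(x+y)\ge e^{-L},
\]
then $a$ has larger mean than $b$ on some affine subspace of codimension
at most $\poly(L)$.
\end{lemma}

\begin{proof}
Take $\eps_0$ and $C$ from Theorem~\ref{thm:km} for the error $\eps/6$.
Put $\eta=e^{-L}/12$, define $K$ by $e^{-K}=e^{-L}\eta^{4L}$, and let
$r=\lceil K^C\rceil$.

A \emph{rectangle} is a nonempty product $S\times S'$, together with a
subspace $H$ such that each factor lies in a coset of $H$. Its
\emph{densities} are those of the factors in these cosets. Its
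\emph{value} is the mean of $\Phi(x+y)$ on $S\times S'$, which is at most
$1$. It is \emph{good} if both factors are $(r,\eps_0)$-flat in their
cosets. With $H=G$, the rectangle $B\times B'$ has densities and value at
least $e^{-L}$. We look for a good rectangle of value at least $e^{-L}/4$.

We use a greedy partition. Let $\tau\ge e^{-K}$, let $r'\ge1$, and let
$\eps'>0$ be fixed. Any subset of an affine space can be divided into a
remainder of density less than $\tau$ and pieces, each of which is
$(r',\eps')$-flat and has density at least $\tau$ in an affine subspace of
codimension $O(r'K)$. Indeed, while the remainder has density at least
$\tau$, pass repeatedly to a subspace that violates flatness. After $O(K)$
increments this gives a flat piece, which we remove. Let $r_1=O(rK)$ be
the codimension bound for $(r',\eps')=(r,\eps_0)$.

\medskip
\noindent\emph{One round.}
Let $S\times S'$ have value $w\ge e^{-L}$ and densities at least $\sigma$,
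where $\eta^2\sigma\ge e^{-K}$. Take $\tau=\eta\sigma$.

First partition $S$ into pieces $S_i$ that are $(r+r_1,\eps_0/10)$-flat,
of density $\beta_i\ge\tau$, in cosets of subspaces $H_i$. Next, for each
$i$, partition the part of $S'$ in each coset of $H_i$ into pieces
$S'_{ij}$ that are $(r,\eps_0)$-flat, of density at least $\tau$, in
cosets of subspaces $H_{ij}$ of codimension at most $r_1$ in $H_i$.
Finally, cut $S_i\times S'_{ij}$ by intersecting $S_i$ with the cosets of
$H_{ij}$, and discard the parts in which $S_i$ has density less than
$\eta\beta_i$. Each of the three operations loses at most a proportion
$\eta$ of $S\times S'$. The remaining rectangles have densities at least
$\eta^2\sigma$, and the codimension has grown by at most $\poly(L)$.

Fix $i,j$ and put $\beta^*=(1+\eps_0/10)\beta_i$. The density of $S_i$ is
at most $\beta^*$ on each coset of $H_{ij}$, and on each affine subspace
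of codimension at most $r$ in such a coset. So a coset yields a good
rectangle unless this density is below $\beta^*/(1+\eps_0)$. Over the
cosets of $H_{ij}$ in $S_i+H_i$, the amount by which the density falls
short of $\beta^*$ has mean $\eps_0\beta_i/10$. On the exceptional cosets
it is at least $\eps_0\beta_i/2$. Hence at most a fifth of the cosets are
exceptional. Their densities are below average, so they contain at most a
fifth of $S_i$.

The discarded pairs contribute at most $3\eta\le w/4$ to the value. If
every good rectangle has value less than $w/4$, then the other rectangles
contribute at least $w/2$ while covering at most a fifth of $S\times S'$.
One of them then has value at least $2w$, and we start a new round with
it.

\medskip
\noindent\emph{The final rectangle.}
Values are at most $1$, so there are at most $2L$ rounds. We obtain a good
rectangle $S\times S'$ with codimension at most $\poly(L)$, densities at
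least $e^{-K}$, and value at least $e^{-L}/4$. Let $T$ be the coset of its
subspace that contains $S+S'$. Let $\rho$ be the density of $x+y$ relative
to the uniform measure on $T$, where $(x,y)$ is uniform in $S\times S'$.

Theorem~\ref{thm:km} gives $\|\rho-1\|_K\le\eps/6$ on $T$. Thus the points
where $|\rho-1|>\eps/3$ contribute at most $2^{-K}$ to $\E_T|\rho-1|$.
Since $(1+\eps)(1-\eps/3)\ge1+\eps/3$,
\[
 e^{-L}/4\le\E_T\rho\Phi\le(1+\eps/3)(\E_Ta-\E_Tb)+3\cdot2^{-K}.
\]
The last term is less than $e^{-L}/4$, so $\E_Ta>\E_Tb$.
\end{proof}

\subsection{Multiplying by a random translate}

To verify decodability we apply the inverse theorem to a dual function, a
device familiar from the work of Peluse and Prendiville~\cite{PP24}.

\begin{lemma}[Random translates]\label{lem:shift}
Fix $0<\eps\le1$ and $1\le d\le s$. There is $C$ with the following
property. Let $f,g:G\to[0,e^L]$, where $f$ is $(d,L^C)$-spread and $g$ is
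$(d-1,L)$-spread. Then
\[
 x\longmapsto\frac{g(x)f(x+h)}{1+\eps}
\]
is $(d-1,L)$-spread for all but a proportion $e^{-L}$ of $h\in G$.
\end{lemma}

\begin{proof}
Take $G'=G$, $X=G^2$, and $\phi_h(x)=(x,x+h)$ with $h$ uniform. Let $\cF$
consist of the products $a(x)b(y)$ of bounded functions. For
$1\le j\le d-1$, let $\cZ_j$ consist of the sums $Q(x)+Q'(y)$ of
polynomials of degree at most $j+1$.

\medskip
\noindent\emph{Decoding.}
We claim that these data are $(K,\poly(K))$-decodable for every $K$.
Suppose~\eqref{eq:local-correlation} holds for $F(x,y)=a(x)b(y)$ and
polynomials $Y_h$, $h\in E$. Set $Y_h=0$ outside $E$. There are complex
numbers $\theta_h$ with $|\theta_h|=\one_E(h)$ such that the bounded
function
\[
 \Psi(x)=\E_h\theta_hb(x+h)\chi(Y_h(x))
\]
satisfies $\E_Ga\Psi\ge e^{-2K}$. Expanding one factor in $\|\Psi\|_2^2$
gives
\[
 e^{-4K}\le\|\Psi\|_2^2
 \le\E_h\|\overline\Psi\,b(\cdot+h)\|_{U^{j+1}}
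 \le\|\Psi\|_{U^{j+2}}.
\]
For the last inequality, note that
$\E_h\|\overline\Psi\,b(\cdot+h)\|_{U^{j+1}}^{2^{j+1}}$ is a Gowers inner
product of order $j+2$, in which half of the functions are
$\overline\Psi$ and the others are bounded.

Since $j+2\le k-1<p$, Theorem~\ref{thm:inverse} provides $Q$ of degree at
most $j+1$ with $|\E_G\Psi\chi(-Q)|\ge\eta$, where
$\eta=\exp(-\poly(K))$. The polynomials
\[
 R_h(y)=Y_h(y-h)+Q(y)-Q(y-h)
\]
have degree at most $j$, and substituting $y=x+h$ gives
\[
 \Bigl|\E_y\,b(y)\chi(-Q(y))\,\E_h\theta_h\chi(R_h(y))\Bigr|\ge\eta.
\]
By Cauchy--Schwarz in $y$, some $h_0$ satisfies
$\E_h\one_E(h)|\E_G\chi(R_h-R_{h_0})|\ge\eta^2$. Define
$Z(x,y)=Q(x)-Q(y)+R_{h_0}(y)$, which belongs to $\cZ_j$. Then
\[
 Y_h(x)-Z(x,x+h)=(R_h-R_{h_0})(x+h).
\]
This polynomial has degree at most $j$. Its bias is at least $\eta^2/2$ on
a subevent of $E$ of probability at least $\eta^2/2$, proving the claim.

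\medskip
\noindent\emph{Finding a variety for $f$.}
Suppose the lemma fails. For a proportion at least $e^{-L}$ of $h$, there
is a variety $W_h$, defined by at most $L$ equations of degree at most
$d-1$, on which $g(x)f(x+h)$ has mean greater than $1+\eps$. Put
\[
 F(x,y)=e^{-2L}g(x)\bigl(f(y)-1-\eps/2\bigr)\in\cF.
\]
Since $\E_{W_h}g\le1$, inequality~\eqref{eq:warning} gives
$\E_xF(x,x+h)\one_{W_h}(x)\ge\frac\eps2e^{-2L}p^{-sL}$.

Apply Lemma~\ref{lem:remove}, with $O(L)$ in place of $L$ and $d-1$ in
place of $d$. It gives sets $W\subseteq G^2$ and $B'\subseteq G$ such that
\[
 \E_{x,h}\one_{B'}(h)(F\one_W)(x,x+h)\ge\exp(-\poly(L)).
\]
Membership of $(x,y)$ in $W$ is determined by the values of $\poly(L)$
polynomials of degree at most $d$, each depending only on $x$ or only on
$y$. Splitting according to these values, we may replace $W$ by a product
$W_1\times W_2$ of varieties, each defined by $\poly(L)$ equations of
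degree at most $d$. The function $e^{-L}g\one_{W_1}$ is an average of
indicator functions. So for some $B\subseteq G$,
\[
 \E_{x,h}\one_B(x)\one_{B'}(h)\,
 \bigl(e^{-L}(f-1-\eps/2)\one_{W_2}\bigr)(x+h)\ge\exp(-\poly(L)).
\]
Now apply Lemma~\ref{lem:convolution}, with $\eps/2$ in place of $\eps$,
to $a=e^{-L}f\one_{W_2}$ and $b=e^{-L}\one_{W_2}$. We obtain an affine
subspace $T$ of codimension at most $\poly(L)$ such that $W_2\cap T$ is
nonempty and $\E_{W_2\cap T}f>1$. For large $C$, this contradicts the
hypothesis on $f$.
\end{proof}

\subsection{Upper bounds for grids}

The averages in the next lemma are higher-dimensional versions of the grid
norms of Kelley, Lovett, and Meka~\cite{KLM24}. We call $t$ the dimension
of the grid and $q_1,\ldots,q_t$ its sides.

\begin{lemma}[Grid averages]\label{lem:grid}
Fix $0<\eps\le1$ and $1\le t\le s+1$. There is $C$ with the following
property. Let $1\le q_1,\ldots,q_t\le L$ be integers. For each
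$v\in[q_1]\times\cdots\times[q_t]$, let $f_v:G\to[0,e^L]$ be
$(t-1,L^C)$-spread. Then, for independent uniform $y_{i,a}\in G$,
\[
 \E\prod_vf_v(y_{1,v_1}+\cdots+y_{t,v_t})\le(1+\eps)^{q_1\cdots q_t}.
\]
\end{lemma}

\begin{proof}
We use induction on $t$. For $t=1$ the average is a product of means, each
at most $1$. Let $t\ge2$, and put $N=q_1\cdots q_t$ and $\eps'=\eps/4$.
For $w\in[q_1]\times\cdots\times[q_{t-1}]$, define
\[
 g_w(x)=(1+\eps')^{-q_t}\prod_{a=1}^{q_t}f_{(w,a)}(x+y_{t,a}).
\]
This function and its partial products take values in $[0,e^{L^2}]$.

Let $C'\ge1$ be the inductive constant for $\eps'$ and $t-1$. Choose
$K=\poly(L)$ with $K\ge L^{2C'}$ and $Ne^{-K}e^{LN}\le\eps'$. Starting
from the constant function $1$, apply Lemma~\ref{lem:shift} with
parameters $\eps'$, $t-1$, and $K$ once for each factor of $g_w$. For
large $C$, it follows that all the $g_w$ are $(t-2,K)$-spread outside an
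event of probability at most $Ne^{-K}$.

The exceptional event contributes at most $\eps'$ to the average. On its
complement, condition on the $y_{t,a}$ and apply the inductive hypothesis
with $L^2$ in place of $L$. The total is at most
\[
 (1+\eps')^{N}(1+\eps')^{N/q_t}+\eps'
 \le(1+3\eps')^N+\eps'\le(1+\eps)^N.\qedhere
\]
\end{proof}

\subsection{From upper bounds to a lower bound}

For real $a$, define the plane vectors
$\mathbf u_\pm(a)=\frac14\bigl(3+a,\ \pm\sqrt3\,(a-1)\bigr)$. Their inner
products are
\begin{equation}\label{eq:kernel}
 \langle\mathbf u_\pm(a),\mathbf u_\pm(b)\rangle=\frac{3+ab}4,
 \qquad
 \kappa(a,b):=\langle\mathbf u_+(a),\mathbf u_-(b)\rangle
 =\frac{3+3a+3b-ab}8.
\end{equation}
The coefficient of $ab$ in $\kappa$ is negative, so an upper bound for an
average of $\kappa$ gives a lower bound for an average of $ab$.
Cauchy--Schwarz will replace $\kappa$ by the first expression. That
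expression has nonnegative coefficients, so Lemma~\ref{lem:grid} can bound
it.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $\eps>0$ be a small constant depending on $k$, and take $c=\eps$. Put
$f=\one_A/\alpha$, and let $q$ be the least even integer with
$q\ge L/\eps$. The function $f/(1+\eps)$ is $(s,L^C)$-spread. For large
$C$, Lemma~\ref{lem:grid} therefore gives the following bound. A grid
average of dimension at most $s+1$, with sides at most $q$ and with $N$
factors each equal to $f$ or $1$, is at most
\begin{equation}\label{eq:grid}
 (1+\eps)^{2N}\le e^{2\eps N}.
\end{equation}

Write $\Lambda_t=\E_{x,h}\prod_{i=0}^{t-1}f(x+ih)$, so that
$\Lambda_1=\Lambda_2=1$. Fix $1\le r\le k-2$. For independent uniform
$y_0,\ldots,y_{r+1}\in G$, the points
\[
 x_i=\sum_{l=0}^{r+1}(i-l)y_l\qquad(0\le i\le r+1)
\]
form a uniformly random progression. The point $x_i$ does not involve
$y_i$, and its other coefficients are nonzero because $k\le p$. Set
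\begin{equation}\label{eq:S0}
 S_0=\E\,\kappa\bigl(f(x_0),f(x_{r+1})\bigr)\prod_{l=1}^rf(x_l)
 =\frac{3\Lambda_r+6\Lambda_{r+1}-\Lambda_{r+2}}8.
\end{equation}

\medskip
\noindent\emph{The middle points.}
Take $q$ independent copies of each of $y_1,\ldots,y_r$. For $v\in[q]^i$,
let $x_l^v$ be obtained from $x_l$ by replacing $y_a$ with its $v_a$th
copy for each $1\le a\le i$. Define
\[
 S_i=\E\prod_{v\in[q]^i}\Bigl(
 \kappa\bigl(f(x_0^v),f(x_{r+1}^v)\bigr)\prod_{l=i+1}^rf(x_l^v)\Bigr)
 \qquad(1\le i\le r).
\]
In $S_{i-1}$, the factor $F_i=\prod_{v\in[q]^{i-1}}f(x_i^v)$ does not
involve $y_i$. Average the product of the other factors over $y_i$. The
$q$th moment of the result is $S_i$, so $S_i\ge0$, and H\"older's
inequality gives
\[
 |S_{i-1}|\le\|F_i\|_{q/(q-1)}\,S_i^{1/q}
 \le\|F_i\|_1^{1-1/q}\,\|F_i\|_\infty^{1/q}\,S_i^{1/q}.
\]
After rescaling the variables and merging those that were not copied,
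$\|F_i\|_1$ is a grid average of dimension $i$ with sides $q,\ldots,q,1$.
It is at most $e^{2\eps q^{i-1}}$ by~\eqref{eq:grid}. Also
$\|F_i\|_\infty^{1/q}\le e^{\eps q^{i-1}}$ by the choice of $q$. Thus
$|S_{i-1}|^{1/q^{i-1}}\le e^{3\eps}S_i^{1/q^i}$, and
\begin{equation}\label{eq:holder}
 S_0\le e^{3r\eps}S_r^{1/q^r}.
\end{equation}

\medskip
\noindent\emph{The two endpoints.}
The points $x_0^v$ do not involve $y_0$, and the points $x_{r+1}^v$ do not
involve $y_{r+1}$. By~\eqref{eq:kernel},
\[
 S_r=\E\Bigl\langle
 \E_{y_{r+1}}\bigotimes_{v\in[q]^r}\mathbf u_+\bigl(f(x_0^v)\bigr),\
 \E_{y_0}\bigotimes_{v\in[q]^r}\mathbf u_-\bigl(f(x_{r+1}^v)\bigr)
 \Bigr\rangle,
\]
where the outer average is over the copies of $y_1,\ldots,y_r$. After
rescaling the variables, each of the two vectors has mean squared norm
\[
 \E\prod_{v\in[q]^r}\frac{3+f(z+\Sigma_v)f(z'+\Sigma_v)}4,
 \qquad \Sigma_v=y_{1,v_1}+\cdots+y_{r,v_r},
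\]
with $z,z'$ and the $y_{i,a}$ independent and uniform. Expanding the
product gives a convex combination of grid averages of dimension $r+1$,
with sides $q,\ldots,q,2$ and factors $f$ or $1$. Cauchy--Schwarz
and~\eqref{eq:grid} now give $S_r\le e^{4\eps q^r}$.

\medskip
\noindent\emph{A recurrence.}
By~\eqref{eq:holder}, we have $S_0\le e^{(3r+4)\eps}\le e^{3k\eps}$.
Substituting this into~\eqref{eq:S0} gives
\[
 1-\Lambda_{r+2}\le6(1-\Lambda_{r+1})+3(1-\Lambda_r)+8(e^{3k\eps}-1).
\]
Starting from $\Lambda_1=\Lambda_2=1$, induction yields
$1-\Lambda_k\le10^k\cdot8(e^{3k\eps}-1)$. For small enough $\eps$ this is
at most $\frac12$.
\end{proof}

\section{Density increments on varieties}\label{sec:iterate}

Theorem~\ref{thm:count} gives one increment. To continue inside a variety,
we consider its equations of lowest degree. If they have a combination of
low rank, we exchange one of them for equations of smaller degree.
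Otherwise we restrict to a random subspace on which they vanish, use
induction there, and lift the result by Lemma~\ref{lem:remove}. The
exchange is the regularization step of Green and Tao~\cite{GT09}. Lampert
and Ziegler~\cite{LZ24} showed that regularizing relative to the equations
of lower degree has polynomial cost, and the same principle is at work
here.

\subsection{Random subspaces of a regular variety}

Polynomials $P_1,\ldots,P_m$ of degree at most $j$ are \emph{$R$-regular
in degree $j$} if
\[
 \|\chi(a_1P_1+\cdots+a_mP_m)\|_{U^j}\le e^{-R}
 \qquad\text{for every nonzero }a\in\F_p^m.
\]
The empty list is regular.

\begin{lemma}[Random subspaces]\label{lem:sample}
There is $C$ with the following property. Let $1\le j\le s$, let
$D\ge s+1$, and put $G'=\F_p^D$. Let $V\subseteq G$ be the zero set of $m$
polynomials that are $R$-regular in degree $j$, where $R\ge(D+m)^C$.
Suppose $|V|\ge p^{2D}$. Then there are affine maps $G'\to G$ with image
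in $V$. A uniformly random such map $\phi$ is injective with probability
$1-O(p^{-D})$. Moreover, every bounded $g$ on $G$ satisfies
\begin{align}
 \E_\phi\|g\circ\phi\|_{U^t}^{2^t}
 &=\frac{\|g\one_V\|_{U^t}^{2^t}}{\|\one_V\|_{U^t}^{2^t}}+O(p^{-D})
 \qquad(1\le t\le s+1),\label{eq:sample-norm}\\
 \E_\phi\bigl|\E_ug(\phi(u))-\E_Vg\bigr|^2&=O(p^{-D}).
 \label{eq:sample-mean}
\end{align}
\end{lemma}

\begin{proof}
Let $P_1,\ldots,P_m$ be the given polynomials. Fix $t$, and view
$\{0,1\}^t$ as a subset of $G'$ by appending zeros. For an affine map
$\psi:G'\to G$, put
\[
 \Pi_g(\psi)=\prod_{v\in\{0,1\}^t}\mathcal C^{|v|}g(\psi(v)).
\]
Let $\mathcal P$ be the space of polynomials of degree at most $j$ on
$G'$, and let $I\subseteq\mathcal P$ consist of those that vanish on
$\{0,1\}^t$. Then $I$ is spanned by the monomial multiples, of degree at
most $j$, of $u_a(u_a-1)$ for $a\le t$ and of $u_a$ for $a>t$. Indeed,
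reducing a member of $\mathcal P$ by these leaves a multilinear polynomial
in $u_1,\ldots,u_t$, which vanishes on the cube only if it is zero. Each
spanning polynomial is a product of $j$ nonzero affine functions, where we
allow the constant function $1$.

Let $\psi$ be uniform among \emph{all} affine maps $G'\to G$. With
$\lambda_1,\ldots,\lambda_m$ independent and uniform in the dual space
$\mathcal P^*$, we have
\[
 \one[\psi(G')\subseteq V]=\E_\lambda\chi(S_\lambda(\psi)),
 \qquad S_\lambda(\psi)=\sum_{i=1}^m\lambda_i(P_i\circ\psi).
\]

Suppose some $\lambda_i$ is nonzero on $I$. Choose a spanning polynomial
$\ell=\ell_1\cdots\ell_j$ for which the numbers $a_i=\lambda_i(\ell)$ are
not all zero. For $1\le b\le j$, let $H_b$ be the space of affine maps
$\ell_bh:u\mapsto\ell_b(u)h$ with $h\in G$. Every $v\in\{0,1\}^t$ is a
zero of some $\ell_b$, and then $\psi(v)$ is unchanged when $\psi$ is
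translated by $H_b$. So $\Pi_g$ is a product of $j$ bounded functions, the
$b$th of which is $H_b$-invariant. The $j$th derivative of $P_i$ is
multilinear, so
\[
 \partial_{\ell_1h_1}\cdots\partial_{\ell_jh_j}S_\lambda
 =\partial_{h_1}\cdots\partial_{h_j}(a_1P_1+\cdots+a_mP_m).
\]
Inequality~\eqref{eq:box}, applied in the space of affine maps, and
regularity now give $|\E_\psi\chi(S_\lambda(\psi))\Pi_g(\psi)|\le e^{-R}$.

The remaining tuples $\lambda$, those vanishing on $I$, have proportion
$p^{-m\dim I}$. The mean of $\chi(S_\lambda(\psi))$ over them is the
indicator that $\psi$ maps $\{0,1\}^t$ into $V$. Hence
\[
 \E_\psi\one[\psi(G')\subseteq V]\,\Pi_g(\psi)
 =p^{-m\dim I}\|g\one_V\|_{U^t}^{2^t}+O(e^{-R}).
\]
For $g=1$ the main term is at least $p^{-m(D+1)^s-2^tsm}$,
by~\eqref{eq:warning}. For large $C$, maps into $V$ therefore exist, and
division gives
\begin{equation}\label{eq:cube}
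 \E_\phi\Pi_g(\phi)
 =\frac{\|g\one_V\|_{U^t}^{2^t}}{\|\one_V\|_{U^t}^{2^t}}+O(p^{-2D}).
\end{equation}

The distribution of $\phi$ is invariant under affine bijections of $G'$.
Thus~\eqref{eq:cube} holds for every cube in $G'$ with linearly
independent directions. These are all but a proportion $O(p^{-D})$ of the
cubes, which proves~\eqref{eq:sample-norm}. Its case $t=1$, applied to
$(g-\E_Vg)/2$, gives~\eqref{eq:sample-mean}. Finally, average the case
$t=1$ of~\eqref{eq:cube} over the characters $g$ of $G$. For each $u\ne0$
this gives $\Pr[\phi(u)=\phi(0)]=|V|^{-1}+O(p^{-2D})$, and a union bound
proves the injectivity claim.
\end{proof}

\subsection{Lifting a variety without changing its type}

In the next lemma, the number of equations of $V$ affects how large $D$
must be. It has no effect on the type of the variety obtained. For this
reason we can apply Theorem~\ref{thm:inverse} on all of $G$, even though
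$V$ is sparse.

\begin{lemma}[Lifting]\label{lem:lift}
There is $C$ with the following property. Let $V$ and $\phi$ be as in
Lemma~\ref{lem:sample}, with $m\le L$ and $D\ge L^C$. Let $F:G\to[-1,1]$,
and let $\rr$ be a type with $|\rr|\le L$. Suppose that, with probability
at least $e^{-L}$, the function $F\circ\phi$ has mean at least $e^{-L}$ on
some variety of type $\rr$ in $G'$. Then there is a variety $W\subseteq G$
of type $\rr$ with $\E_VF\one_W>0$.
\end{lemma}

\begin{proof}
Take $X=G$, let $\cF$ contain all bounded functions, and let $\cZ_i$ be
the polynomials of degree at most $i$, for $1\le i\le s$. We claim that
there are constants $C_0,C_1$ such that these data are
$(K,K^{C_0})$-decodable whenever $K\ge L$ and $D\ge K^{C_1}$.

Suppose~\eqref{eq:local-correlation} holds on $E$ for some bounded
function and polynomials $Y_\phi$ of degree at most $i$. Set $Y_\phi=0$
outside $E$. Choose $\theta_\phi$ with $|\theta_\phi|=\one_E(\phi)$ so
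that multiplication by $\theta_\phi$ makes each correlation nonnegative.
With $u$ uniform in $G'$, define
\[
 \Psi(x)=\E_{\phi,u}\bigl[\theta_\phi\chi(Y_\phi(u))\bigm|\phi(u)=x\bigr],
\]
taking $\Psi(x)=0$ if the conditioning event is empty. This function is
bounded and supported on $V$. By Cauchy--Schwarz and the definition of
$\Psi$,
\[
 e^{-4K}\le\E_{\phi,u}|\Psi(\phi(u))|^2
 =\E_\phi\theta_\phi\,\E_u\overline{\Psi(\phi(u))}\chi(Y_\phi(u))
 \le\E_\phi\|\Psi\circ\phi\|_{U^{i+1}}.
\]
We have $\|\one_V\|_{U^{i+1}}\ge p^{-sK}$ by~\eqref{eq:warning}. For large
$C_1$, Jensen's inequality and~\eqref{eq:sample-norm} therefore give
$\|\Psi\|_{U^{i+1}}\ge e^{-O(K)}$.

Theorem~\ref{thm:inverse} provides $Z\in\cZ_i$ with
$|\E_G\Psi\chi(-Z)|\ge\eta$, where $\eta=\exp(-\poly(K))$. Since $\Psi$ is
supported on $V$, also $|\E_V\Psi\chi(-Z)|\ge\eta$.
By~\eqref{eq:sample-mean},
\[
 \bigl|\E_\phi\theta_\phi\,\E_{G'}\chi(Y_\phi-Z\circ\phi)\bigr|
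 =\bigl|\E_{\phi,u}\bigl(\Psi\chi(-Z)\bigr)(\phi(u))\bigr|
 \ge\eta-O(p^{-D/2})\ge\eta/2,
\]
again for large $C_1$. Thus $Y_\phi-Z\circ\phi$ has bias at least $\eta/4$
on a subevent of $E$ of probability at least $\eta/4$. Its degree is at
most $i$, which proves the claim.

By~\eqref{eq:warning} and the claim, Lemma~\ref{lem:remove} applies to $F$
with $O(L)$ in place of $L$, provided $C$ is large. It gives a set
$W=\{x:\Gamma(\ZZ(x))=0\}$ and $\zeta=\exp(-\poly(L))$ such that
$\E_u(F\one_W)(\phi(u))\ge\zeta$ with probability at least $\zeta$. Each
member of $\ZZ$ has degree at most its weight, so $W$ is a variety of type
$\rr$. If $\E_VF\one_W\le0$, then~\eqref{eq:sample-mean} gives
$\zeta^3=O(p^{-D})$, which is false for large $C$.
\end{proof}

\subsection{One step of the iteration}

We now show that one can always raise the density or remove an equation.
The number of equations added in a given degree depends only on $L$ and on
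the numbers of equations in strictly larger degrees. In the rest of this
section, $c$ is the constant of Theorem~\ref{thm:count}.

\begin{lemma}[Increment or removal]\label{lem:step}
There is $C$ with the following property. Let $A\subseteq G$ be
progression-free, with density at least $\alpha\ge e^{-L}$ on a variety
$V$ of type $\mm$. Suppose $\dim G\ge(L+|\mm|)^C$. Then there are
$i\in\{1,\ldots,s+1\}$ and a variety $V'$ of some type $\mm'$ such that,
for $1\le l\le s$,
\begin{equation}\label{eq:types}
 \begin{aligned}
 m'_l&=m_l&&\text{if }l>i,\\
 m'_l&=m_l-1&&\text{if }l=i,\\
 m_l\le m'_l&\le m_l+(L+m_i+\cdots+m_s)^C&&\text{if }l<i.
 \end{aligned}
\end{equation}
The density of $A$ on $V'$ is at least $\vartheta_i(1-e^{-L})\alpha$,
where $\vartheta_i=1$ for $i\le s$ and $\vartheta_{s+1}=1+c$.
\end{lemma}

For $i=s+1$ the sum $m_i+\cdots+m_s$ is empty. We do not require
$V'\subseteq V$.

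\begin{proof}
By downward induction on $j$, we prove the lemma for types with
$m_1=\cdots=m_{j-1}=0$, with a constant $C_j$ and with $i\ge j$.

If $j=s+1$, then $V=G$. For a progression-free set, the average in
Theorem~\ref{thm:count} is at most $1/|G|$. This is less than
$\frac12\alpha^k$ when $C_{s+1}$ is large. So the hypothesis of that
theorem fails, and we obtain the conclusion with $i=s+1$.

Now let $j\le s$, and put $M=L+m_j+\cdots+m_s$. We choose $D=\poly(M)$
large enough for the argument below, then $R=\poly(M)$ as
Lemma~\ref{lem:sample} requires, and finally $C_j$. Let
$P_1,\ldots,P_{m_j}$ be the equations of $V$ listed in degree $j$, and let
$V_j\supseteq V$ be their zero set.

\medskip
\noindent\emph{The irregular case.}
Suppose these polynomials are not $R$-regular in degree $j$. After an
invertible linear change of the list, we may assume that
$\|\chi(P_1)\|_{U^j}>e^{-R}$. If $j=1$, then $P_1$ is constant. It is zero
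because $V$ is nonempty, and we omit it. If $j\ge2$, then by
Theorem~\ref{thm:rank}, $P_1$ is a function of $\poly(M)$ polynomials of
degree at most $j-1$. Partition $V$ according to their values, and choose
a part on which $A$ has density at least $\alpha$. Once these values are
prescribed, the equation $P_1=0$ is redundant. In both cases the
conclusion holds with $i=j$.

\medskip
\noindent\emph{The regular case.}
Suppose the polynomials are $R$-regular. For large $C_j$,
inequality~\eqref{eq:warning} gives $|V_j|\ge p^{2D}$. Let
$\phi:\F_p^D\to V_j$ be the random map of Lemma~\ref{lem:sample}. Put
$\gamma=e^{-L-2}$ and
\[
 F_0=\bigl(\one_A-(1-\gamma)\alpha\bigr)\one_V,
 \qquad\text{so that}\qquad
 \E_{V_j}F_0\ge\gamma\alpha p^{-sM}.
\]
For large $D$, Lemma~\ref{lem:sample} and Chebyshev's inequality show
that, with probability at least $\frac12$, the map $\phi$ is injective and
$F_0\circ\phi$ has positive mean. For such a map, $\phi^{-1}(A)$ is
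progression-free and has density at least $(1-\gamma)\alpha$ on
$\phi^{-1}(V)$. The latter is a variety of type
$(0,\ldots,0,m_{j+1},\ldots,m_s)$.

Apply the inductive hypothesis in $\F_p^D$, with $L+2$ in place of $L$.
For each such $\phi$ it gives an index $i\ge j+1$ and a variety, of some
type $\rr$, on which $\phi^{-1}(A)$ has density at least
\[
 \beta=\vartheta_i(1-\gamma)^2\alpha.
\]
Here $|\rr|\le\poly(M)$, so there are only $\poly(M)$ possible pairs
$(i,\rr)$. Fix the most likely pair. Whenever it occurs, the pullback of
$F=\one_A-(1-\gamma)\beta$ has mean at least $\gamma\beta$ on a variety of
type $\rr$.

The bounds on this mean, on the probability of the pair, and on $|\rr|$ do
not depend on $D$. We can therefore take $D$ large enough to apply
Lemma~\ref{lem:lift} to $V_j$ and $F$, with $\poly(M)$ in place of $L$. It
gives a variety $W\subseteq G$ of type $\rr$ such that $V'=V_j\cap W$ is
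nonempty and the density of $A$ on $V'$ is at least
\[
 \vartheta_i(1-\gamma)^3\alpha\ge\vartheta_i(1-e^{-L})\alpha.
\]
The type of $V'$ is obtained from $\rr$ by adding $m_j$ in position $j$.
Since $x+2\le x^2$ for $x\ge2$, the inductive bounds on $\rr$
give~\eqref{eq:types} once $C_j\ge2C_{j+1}$.
\end{proof}

\subsection{Counting the steps}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L$ exceed a sufficiently large constant, and let $A\subseteq\F_p^n$
be progression-free with density at least $2e^{-L}$. Starting from the
whole space, with type $(0,\ldots,0)$, apply Lemma~\ref{lem:step}
repeatedly. At each step take $\alpha$ to be the current density. Stop
after $\lfloor e^L/2\rfloor$ steps, or earlier if the condition on the
dimension fails. The factors $1-e^{-L}$ have product at least $\frac12$,
so the density never falls below $e^{-L}$.

Let $N_i$ be the number of steps with outcome $i$, and let $T_l$ be the
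total number of equations added in degree $l$. Densities are at most $1$,
so $N_{s+1}\le L/\log(1+c)$. At all times $m_l\le T_l$, and an equation
can be removed only after it has been added. Hence~\eqref{eq:types} gives
\[
 N_l\le T_l\le\sum_{i=l+1}^{s+1}N_i\,(L+T_i+\cdots+T_s)^C
 \qquad(1\le l\le s).
\]
The right side involves only indices larger than $l$. By downward
induction, every $N_l$ and $T_l$ is at most $\poly(L)$.

The process therefore takes at most $\poly(L)$ steps, which is fewer than
$\lfloor e^L/2\rfloor$. It must have stopped because the condition on the
dimension failed, so
\[
 n<(L+T_1+\cdots+T_s)^C\le L^{C'}
\]
for a constant $C'$. For large $n$, taking $L=n^{1/C'}$ shows that every
progression-free set has density less than $2\exp(-n^{1/C'})$. The
multiplicative constant in the theorem covers the remaining values of $n$.
\end{proof}

\subsection{Affine subspaces}

We first count lines by the averaging argument of
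Varnavides~\cite{Var59}, and then add one direction at a time.

\begin{proof}[Proof of Corollary~\ref{cor:subspaces}]
Let $t=1$. For $p=2$ the probability is the square of the density, so
assume $p\ge3$. By Theorem~\ref{thm:main} with $k=p$, there is
$D=\poly(L)$ such that every subset of $\F_p^D$ of density at least
$e^{-L}/2$ contains a line. Let $\psi:\F_p^D\to\F_p^n$ be a uniformly
random affine map. The expected density of $\psi^{-1}(A)$ is at least
$e^{-L}$. So with probability at least $e^{-L}/2$, this set has density at
least $e^{-L}/2$ and contains a line. Composing $\psi$ with an independent
uniformly random injective affine map $\F_p\to\F_p^D$ gives a uniformly
random affine map $\F_p\to\F_p^n$. Its image lies in $A$ with probability
at least $\frac12e^{-L}p^{-2D}$, as required.

Now let $t\ge2$. For $\mathbf h=(h_1,\ldots,h_{t-1})$, put
\[
 A_{\mathbf h}=\{x:x+\operatorname{span}(h_1,\ldots,h_{t-1})\subseteq A\}.
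\]
By induction, the mean density of $A_{\mathbf h}$ is at least $e^{-K}$ for
some $K=\poly(L)$. Thus $A_{\mathbf h}$ has density at least $e^{-K}/2$
for a proportion at least $e^{-K}/2$ of the tuples $\mathbf h$. Applying
the case $t=1$ to these sets proves the first assertion. The second
follows because a random affine map $\F_p^t\to\F_p^n$ fails to be
injective with probability at most $p^{t-n}$, which is less than
$\exp(-L^C)$ when $n\ge2L^C+t$.
\end{proof}

\end{document}
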